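\documentclass[letterpaper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\newtheorem{obs}[thm]{Observation}
\newtheorem{question}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{dfn}[thm]{Definition}
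\numberwithin{equation}{section}

\title{Discontinuity of the Potts transition in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a non-elementary word hyperbolic group and let $q>2$. We show that on every Cayley graph of $G$, the wired random-cluster model with cluster weight $q$ has an infinite cluster at its critical point. Hence the Potts model with three or more states has a discontinuous phase transition on these graphs, and the same holds on the regular tessellations of real hyperbolic spaces. The bound on $q$ is optimal.

\medskip
\noindent{\bf MSC classes:} 20F67, 60K35, 82B20, 82B26
\end{abstract}

\maketitle

\section{Introduction}

A word hyperbolic group may be far from free: it can be one-ended, and it can have property (T). Nevertheless, its finite subsets are arranged much like finite subsets of a tree. One way to test the strength of this resemblance is to take a stochastic model that can be solved on trees and to ask which features of the solution survive on every Cayley graph of the group.

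The model considered here is the random-cluster model of C. M. Fortuin and P. W. Kasteleyn \cite{FK72}, which contains Bernoulli percolation and encodes the Ising and Potts models. On a finite graph, the \emph{random-cluster measure} with parameters $p\in(0,1)$ and $q\ge1$ selects a set $\omega$ of open edges with probability proportional to
\[
p^{\#\{\text{open edges}\}}\,(1-p)^{\#\{\text{closed edges}\}}\,q^{\#\{\text{clusters of }\omega\}}.
\]
On an infinite, connected, locally finite graph $\Gamma=(V,E)$, one takes limits along finite sets $\Lambda\nearrow V$. Deleting $V\setminus\Lambda$ leads to the \emph{free} measure $\phi^f_p$, and collapsing $V\setminus\Lambda$ to one vertex leads to the \emph{wired} measure $\phi^w_p$. For quasi-transitive $\Gamma$ we put
\[
\theta(p):=\max_{x\in V}\phi^w_p(x\lr\infty),\qquad p_c=p_c(\Gamma,q):=\inf\{p:\theta(p)>0\}.
\]
The phase transition is \emph{continuous} if $\theta(p_c)=0$ and \emph{discontinuous} otherwise. For integer $q\ge2$, the number $\phi^w_p(x\lr\infty)$ is the spontaneous magnetization of the $q$-state Potts model at inverse temperature $\beta=-\log(1-p)$.

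O. H\"aggstr\"om, J. Jonasson and R. Lyons studied the order of this transition on non-amenable graphs and left it undecided \cite[Section 3]{HJL02a}. The expected answer for $q>2$ is recorded by T. Hutchcroft:

\begin{conj}[see {\cite[Section 1.2]{Hut23}}]\label{conj:main}
If $q>2$, then the phase transition of the random-cluster model is discontinuous on every non-amenable transitive graph.
\end{conj}

The value $2$ comes from the solvable cases. It is the threshold on regular trees, by work of H\"aggstr\"om \cite{Hag96}, and on complete graphs, by work of B. Bollob\'as, G. Grimmett and S. Janson \cite{BGJ96}. The geometry of the graph does matter. On $\Z^2$ the transition is continuous for $q\le4$ \cite{DST17} and discontinuous for $q>4$ \cite{DGHMT21}. On $\Z^d$, discontinuity has been obtained by taking $q$ large \cite{LMMRS91} or, for integer $q\ge3$, by taking $d$ large \cite{BC03}.

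On non-amenable unimodular transitive graphs, continuity was proved for $q=1$ by I. Benjamini, R. Lyons, Y. Peres and O. Schramm \cite{BLPS99} and for $q=2$ by Hutchcroft \cite{Hut23}. In the other direction, Jonasson \cite{Jon99} showed that when $q$ is large in terms of the graph, the free and wired measures on a non-amenable regular graph differ on an interval of parameters. Further results with a large parameter appear in \cite{HJL02a} and \cite{Sch01}. We know of no one-ended graph for which Conjecture \ref{conj:main} was previously proved for all $q>2$.

For $q=1$, hyperbolic geometry has been very effective. Hutchcroft \cite{Hut19} found a nonuniqueness phase on hyperbolic graphs by means of a \emph{magic lemma}, which describes a finite set as seen from a typical one of its points, and of \emph{barriers} that clusters rarely cross. I. Choi and D. Seo \cite{CS25} gave the magic lemma an intrinsic form and proof, and carried both tools to acylindrically hyperbolic groups. (Nonuniqueness for $q=1$ has since been announced on all non-amenable quasi-transitive graphs \cite{OAI26}.) We use these two tools to settle Conjecture \ref{conj:main} for hyperbolic groups.

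\begin{theorem}\label{thm:main}
Let $\Gamma$ be a connected, locally finite, quasi-transitive graph that is unimodular, non-amenable and Gromov hyperbolic. Then $\theta(p_c)>0$ for every real $q>2$.
\end{theorem}

By \cite{Hut23}, the conclusion fails at $q=2$. The theorem covers:
\begin{itemize}
\item every Cayley graph of every non-elementary word hyperbolic group, such as a closed hyperbolic surface group, a cocompact lattice in a rank-one simple Lie group, or an infinite hyperbolic group with property (T);
\item every regular tessellation of $\mathbb{H}^2$ by compact polygons;
\item the $1$-skeleton of every tessellation of $\mathbb{H}^d$, $d\ge 2$, by compact polytopes with a discrete cocompact symmetry group.
\end{itemize}
Together with \cite[Section 2.4 and Theorem 3.1]{HJL02a}, it gives the other usual signs of a first-order transition.

\begin{cor}
For $\Gamma$ and $q$ as in Theorem \ref{thm:main}, we have $\phi^f_{p_c}\ne\phi^w_{p_c}$, and $p\mapsto\phi^w_p(e\text{ is open})$ jumps at $p_c$ for some edge $e$. For integer $q\ge3$, the $q$ monochromatic Gibbs states of the Potts model are distinct at the critical temperature.
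\end{cor}

The barrier estimates of \cite{Hut19} and \cite{CS25} rest on the BK inequality, which fails for $q>1$. We replace them with a statement that involves no particular model. A \emph{finite-range factor} is a random set of vertices obtained from i.i.d.\ labels by an equivariant rule of bounded radius; see Definition \ref{dfn:factor}. We write $(x|y)_v$ for the Gromov product.

\begin{theorem}\label{thm:barrier}
Let $\Gamma$ be as in Theorem \ref{thm:main}. For all $D,\epsilon>0$ there exists $\eta>0$ with the following property. If $W$ is a finite-range factor of density at most $\eta$, then for each $v\in V$,
\[
\Prob\big(\text{some path in $W$ has endpoints $x,y$ with $(x|y)_v\le D$}\big)\le\epsilon.
\]
\end{theorem}

Thus, with high probability, the complement of $W$ is a barrier between any two sets that are seen from $v$ at a definite angle. It is essential that $\eta$ does not depend on the radius of the rule.

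\subsection{A map of the proof}

Subsection \ref{sub:strategy} reduces Theorem \ref{thm:main} to two opposite statements about the susceptibility, and Subsection \ref{sub:intuition} explains why they should hold. In Section \ref{sec:closure} the magic lemma yields a linear bound for a local convexification of finite sets. Section \ref{sec:barrier} transfers this bound to random sets and proves Theorem \ref{thm:barrier}. Sections \ref{sec:diverge} and \ref{sec:merge} prove the two statements about the susceptibility and can be read in either order. The hypothesis $q>2$ is used only in Section \ref{sec:merge}.

Besides the magic lemma and the barrier method, three ideas are borrowed.
\begin{itemize}
\item M. Fr\k{a}czyk \cite{Fra25} showed that a sparse factor of i.i.d.\ inherits properties of finite sets, by locating the information carried by a rare event. Lemma \ref{lem:info} is our version of his entropy support maps.
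\item The passage from a superexponential estimate to an inequality of Ancona type \cite{Anc87}, in Section \ref{sec:diverge}, is modelled on S. Gou\"ezel's work on random walks \cite{Gou14}.
\item The monotone coupling in Lemma \ref{lem:coupling} is the one of \cite{HJL02b}.
\end{itemize}
We prove the versions that we need. The magic lemma is the only result quoted in the proofs that is not standard background.

\subsection{Discussion}

Conjecture \ref{conj:main} is not settled here for general non-amenable graphs. In particular, our argument does not reach the generality of \cite{CS25}. Section \ref{sec:closure} uses that the convex hull of a connected set is not much larger than the set itself, and this is false inside a flat.

\begin{question}
Does Theorem \ref{thm:main} hold for the Cayley graphs of all acylindrically hyperbolic groups? Does it hold for $\Z^3*\Z$?
\end{question}

On regular trees with $q>2$, the free and wired measures differ on a whole interval \cite{Hag96}. We obtain this only at the point $p_c$.

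\begin{question}
For $\Gamma$ and $q$ as in Theorem \ref{thm:main}, is the critical point of the free measure strictly larger than $p_c$?
\end{question}

\section{Preliminaries I: The random-cluster model}\label{sec:prob}

From now on $\Gamma$ is as in Theorem \ref{thm:main} and $q\ge1$. Let $d$ be the graph metric, let $B_r(x)$ be the set of vertices within distance $r$ of $x$, and put $\vol(r):=\max_x\#B_r(x)$. An edge \emph{touches} a set of vertices if at least one of its endpoints is in the set, and it is \emph{inside} the set if both are.

\subsection{Basic properties}

We allow finite graphs to have multiple edges and a separate parameter $p_e$ on each edge. For $s\in[0,1)$ we write
\[
\hat s:=\frac{s}{s+q(1-s)}.
\]

\begin{fact}[{\cite[Chapter 3]{Gri06}}]\label{fact:finite}
Random-cluster measures on finite graphs have the following properties.
\begin{enumerate}
\item Given the states of any other edges, $e$ is open with probability between $\hat p_e$ and $p_e$.
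\item Conditioning an edge to be closed (resp.\ open) gives the random-cluster measure of the graph with this edge deleted (resp.\ contracted).
\item (FKG) Increasing events are positively correlated.
\item Raising parameters, adding edges and identifying vertices all increase the measure stochastically.
\item Let $\mathcal K$ be the cluster of a given vertex. Given $\mathcal K$ and the states of the edges touching it, the other edges follow the random-cluster measure of the graph with $\mathcal K$ deleted. This law is dominated by the original one.
\end{enumerate}
\end{fact}

For finite $\Lambda\subseteq V$, let $\phi^f_{\Lambda,p}$ be the measure on the subgraph induced by $\Lambda$. Next, collapse $V\setminus\Lambda$ to a single vertex $\gh$, the \emph{ghost}, and discard loops. Join each vertex of $\Lambda$ to $\gh$ by an extra \emph{ghost edge} with parameter $h\in[0,1)$. The measure on this graph is denoted by $\phi^w_{\Lambda,p,h}$, and we omit $h$ when it is $0$. An event is \emph{local} if it depends on finitely many edges.

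\begin{fact}[{\cite[Chapters 4 and 5]{Gri06}, \cite[Section 2.3]{HJL02a}}]\label{fact:infinite}
We have $0<p_c<1$, and the following hold.
\begin{enumerate}
\item If $\cA$ is increasing and local, then $\phi^w_{\Lambda,p}(\cA)$ decreases to $\phi^w_p(\cA)$ as $\Lambda\nearrow V$. Also, $\phi^w_{B_r(x),p}(x\lr\gh)\to\phi^w_p(x\lr\infty)$ as $r\to\infty$.
\item Let $\Lambda$ be finite. Under $\phi^w_p$, given the edges that do not touch $\Lambda$, the edges touching $\Lambda$ follow the random-cluster measure of the graph they span, with some identifications among the vertices outside $\Lambda$. This law is dominated by $\phi^w_{\Lambda,p}$.
\end{enumerate}
\end{fact}

In infinite volume, $x\lr y$ always means that a finite open path of $\Gamma$ joins $x$ to $y$. We set
\[
\tau_p(x,y):=\phi^w_p(x\lr y),\qquad \tau^f_p(x,y):=\sup_\Lambda\phi^f_{\Lambda,p}(x\lr y),\qquad \chi_p:=\max_{x}\sum_{y\in V}\tau^f_p(x,y),
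\]
and call $\chi_p$ the \emph{susceptibility}. By Fact \ref{fact:finite}(1) and (3),
\begin{equation}\label{eqn:super}
\tau_p(x,z)\ge\tau_p(x,y)\tau_p(y,z),\qquad \tau_p(x,y)\ge\hat p^{\,d(x,y)}.
\end{equation}

A weak substitute for the BK inequality holds for distinct clusters. It is proved in Appendix \ref{app}.

\begin{lem}\label{lem:distinct}
Let $U,U'\subseteq V$ be disjoint. Let $\cA$ be a union of increasing local events that depend on edges inside $U$, and let $\cA'$ depend on edges inside $U'$. Then
\[
\phi^w_p\big(\cA\cap\cA'\cap\{U\nlr U'\}\big)\le\phi^w_p(\cA)\,\phi^w_p(\cA').
\]
\end{lem}

\subsection{Factors of i.i.d.}

Give each $z\in V$ a \emph{label} $(\zeta_{z,i})_{i\ge1}$, where the $\zeta_{z,i}$ are independent uniform signs.

\begin{dfn}\label{dfn:factor}
A random set $W\subseteq V$ is a \emph{factor of range $R$} if it is a measurable $\Aut(\Gamma)$-equivariant function of the labels and each event $\{x\in W\}$ is determined by the labels in $B_R(x)$. It is a \emph{finite-range factor} if this holds for some integer $R\ge1$. Its \emph{density} is $\dens(W):=\max_x\Prob(x\in W)$.
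\end{dfn}

Unimodularity enters through the mass-transport principle \cite[Section 8.2]{LP16}. There are orbit representatives $o_1,\dots,o_J$ and positive weights $\alpha_1,\dots,\alpha_J$ with sum $1$ such that
\begin{equation}\label{eqn:mtp}
\sum_j\alpha_j\sum_{z\in V}F(o_j,z)=\sum_j\alpha_j\sum_{x\in V}F(x,o_j)
\end{equation}
for every $F:V^2\to[0,\infty]$ that is invariant under the diagonal action of $\Aut(\Gamma)$.

We say that $x$ \emph{$r$-escapes} if its cluster is not contained in $B_r(x)$. In particular, a vertex connected to the ghost $r$-escapes. The next lemma is also proved in Appendix \ref{app}.

\begin{lem}\label{lem:coupling}
Let $p_0\in(0,1)$ satisfy $\theta(p_0)=0$ and let $\eta>0$. Then there exist $r\ge1$, $p_1\in(p_0,1)$, $h_1\in(0,1)$ and a finite-range factor $W$ with $\dens(W)\le\eta$ such that the following holds. For all $p\le p_1$, $h\le h_1$ and finite $\Lambda$, the set
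\[
\{x: B_r(x)\subseteq\Lambda\text{ and $x$ $r$-escapes}\}
\]
under $\phi^w_{\Lambda,p,h}$ is stochastically dominated by $W$.
\end{lem}

\subsection{Overview of the strategy}\label{sub:strategy}

We will prove the following two statements.

\begin{prop}\label{prop:infinite}
Let $q\ge1$. If $\theta(p_c)=0$, then $\chi_{p_c}=\infty$.
\end{prop}

\begin{prop}\label{prop:finite}
Let $q>2$ and $p\in(0,1)$. If $\theta(p)=0$, then $\chi_p<\infty$.
\end{prop}

When $q>2$, the assumption $\theta(p_c)=0$ leads to both conclusions at $p=p_c$, which is absurd. Hence Theorem \ref{thm:main} follows from these propositions.

\subsection{Intuition from the binary tree}\label{sub:intuition}

This subsection is only motivation.

Suppose that two graphs share nothing but a vertex $o$ and the ghost, and that $o\lr\gh$ has probability $m_1$ in the first and $m_2$ in the second. In their union, the probability is
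\[
m_1\oplus m_2:=\frac{m_1+m_2+(q-2)m_1m_2}{1+(q-1)m_1m_2}.
\]
For $q>2$ and small positive $m_1,m_2$, this exceeds $m_1+m_2$. On the rooted binary tree, moving up one generation replaces $m$ with $(\hat pm)\oplus(\hat pm)$. The susceptibility diverges when $2\hat p=1$. Because of the quadratic gain, a positive fixed point appears before that, and it appears away from $0$.

In a one-ended graph there are no separate subtrees, and cutting the graph into pieces would cost more than the gain. We therefore leave the graph intact and divide only the set of ghost edges. Reveal the cluster of $o$ edge by edge, and follow the linear approximation $u$ to the conditional probability of $o\lr\gh$. This is a martingale. Each time $u$ reaches a fixed level, we divide the ghost edges into two groups that carry comparable shares of $u$ and are seen from some vertex at a definite angle. By Theorem \ref{thm:barrier}, the two groups are unlikely to be connected except through $o$. They then combine almost according to $\oplus$, and the gain pays for the errors.

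As a result, the true probability is at least its linear approximation, up to a level that does not depend on $h$. If $\chi_p$ were infinite, an arbitrarily weak field would produce a magnetization of order one, which is impossible when $\theta(p)=0$.

\section{Preliminaries II: Hyperbolic graphs}\label{sec:hyp}

We view $\Gamma$ as a geodesic metric space with edges of length $1$. We write $[x,y]$ for a geodesic, $\NN_R(\cdot)$ for the closed $R$-neighborhood, and
\[
(x|y)_v:=\tfrac12\big(d(v,x)+d(v,y)-d(x,y)\big),\qquad \HH_D(v,y):=\{z:(z|y)_v\ge D\}.
\]
The sets $\HH_D(v,y)$ are called \emph{halfspaces}. The function $(\cdot|y)_v$ is $1$-Lipschitz, is at most $d(v,\cdot)$, and is nondecreasing along geodesics that start at $v$.

\begin{fact}[{\cite[Chapter III.H.1]{BH99}}]\label{fact:hyp}
There is an integer $\delta\ge1$ for which the following hold.
\begin{enumerate}
\item $(x|z)_v\ge\min\{(x|y)_v,(y|z)_v\}-\delta$ for all $x,y,z,v$.
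\item If $x'\in[v,x]$, $y'\in[v,y]$ and $d(v,x')=d(v,y')\le(x|y)_v$, then $d(x',y')\le\delta$.
\item $(x|y)_v\le d(v,[x,y])\le(x|y)_v+\delta$.
\item Each side of a geodesic quadrilateral lies in the $2\delta$-neighborhood of the other three.
\item If every subpath of $\gamma$ of length at most $10\delta$ is a geodesic, then each geodesic between the endpoints of $\gamma$ lies in $\NN_{3\delta}(\gamma)$.
\end{enumerate}
\end{fact}

Item (5) is \cite[Theorem III.H.1.13]{BH99}. We fix $\delta$ for the rest of the paper.

Fix $v\in V$, and set $\varrho(x,y)=2^{-(x|y)_v/\delta}$ for $x\ne y$ and $\varrho(x,x)=0$. By Item (1), $\varrho(x,z)\le2\max\{\varrho(x,y),\varrho(y,z)\}$. Frink's chain construction (see \cite{Sch06}) then gives a metric $\rho_v$ on $V$, the \emph{visual metric}, with
\begin{equation}\label{eqn:visual}
\tfrac14\cdot2^{-(x|y)_v/\delta}\le\rho_v(x,y)\le2^{-(x|y)_v/\delta}\qquad(x\ne y).
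\end{equation}

Finally, we state the magic lemma. Choi and Seo prove it for uniformly locally finite subsets of any Gromov hyperbolic space, and $V$ is such a subset of $\Gamma$.

\begin{prop}[{\cite[Proposition 4.1]{CS25}}]\label{prop:magic}
For all $\epsilon,D>0$ there exists $N$ with the following property. Every finite $A\subseteq V$ has a subset $A'$ with $\#A'\ge(1-\epsilon)\#A$ such that, for each $a\in A'$, there are points $y_1,y_2$ with
\[
\#\big(A\setminus(\HH_D(a,y_1)\cup\HH_D(a,y_2))\big)\le N.
\]
\end{prop}

Since $\Gamma$ has bounded degree, this can also be read off from Hutchcroft's version in $\mathbb H^d$ \cite[Proposition 4.1]{Hut19} and the Bonk--Schramm embedding \cite{BS00}.

\section{Magic lemma and midpoint closure}\label{sec:closure}

We need a way of convexifying a set that is local, so that it preserves finite-range factors. Put $\ell:=20\delta$. A \emph{midpoint} of vertices $x,y$ is a vertex $m$ on a geodesic from $x$ to $y$ with $|d(x,m)-d(m,y)|\le1$.

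\begin{dfn}\label{dfn:closure}
A set $A\subseteq V$ is \emph{closed} if it contains all midpoints of all pairs $x,y\in A$ with $\ell<d(x,y)\le2\ell$. Given $S\subseteq V$, let $S_0:=S$, and obtain $S_{n+1}$ from $S_n$ by adding the midpoints of all such pairs in $S_n$. The \emph{closure} $\cl(S):=\bigcup_nS_n$ is the smallest closed set containing $S$.
\end{dfn}

We call $x$ and $y$ \emph{parents} of the added midpoint. Its distance to each parent lies in $[10\delta,\ell]$. The goal of this section is:

\begin{prop}\label{prop:linear}
There exists $K\ge1$ such that $\#\cl(S)\le K\cdot\#S$ for every finite $S\subseteq V$.
\end{prop}

Linear bounds for other kinds of hulls appear in \cite{BE12} and \cite[Proposition 6.9]{LKM26}. We begin with three observations. An \emph{$s$-chain} is a finite sequence of vertices with consecutive distances at most $s$. A set is \emph{$s$-connected} if any two of its points are joined by an $s$-chain within the set.

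\begin{obs}\label{obs:chain}
If $A$ is closed and $x,y$ are joined by an $\ell$-chain in $A$, then $[x,y]\subseteq\NN_{13\delta}(A)$.
\end{obs}

\begin{proof}
Among the $\ell$-chains $(x_0,\dots,x_n)$ in $A$ from $x$ to $y$ with the least $n$, take one that minimizes $\sum_id(x_{i-1},x_i)^2$. Let $0<i<n$. Since $n$ is minimal, $\ell<d(x_{i-1},x_{i+1})\le2\ell$. Hence the midpoints of this pair belong to $A$, and any of them may replace $x_i$. By the minimality of the sum, $x_i$ is itself a midpoint.

Join consecutive vertices of the chain by geodesics to get a path $\gamma\subseteq\NN_{10\delta}(A)$. If $n\le1$, then $\gamma$ is a geodesic. Otherwise each piece has length at least $10\delta$, and any two consecutive pieces form a geodesic. In both cases Fact \ref{fact:hyp}(5) applies.
\end{proof}

\begin{obs}\label{obs:hull}
Finite sets have finite closures. If $S\subseteq\HH_D(a,y)$, then $\cl(S)\subseteq\HH_{D-6\delta}(a,y)$.
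\end{obs}

\begin{proof}
Let $\hull(S)$ be the union of the geodesics with endpoints in $S$. By Fact \ref{fact:hyp}(4), a geodesic with endpoints in $\hull(S)$ lies in $\NN_{2\delta}(\hull(S))$.

Let $x_1,x_2$ be vertices within $4\delta$ of points $x_1',x_2'\in\hull(S)$, with $d(x_1,x_2)>\ell$. A midpoint $m$ of $x_1,x_2$ is at least $10\delta$ away from both, so it is not within $2\delta$ of $[x_1,x_1']\cup[x_2,x_2']$. It is therefore within $2\delta$ of $[x_1',x_2']$. This shows that $V\cap\NN_{4\delta}(\hull(S))$ is closed. Hence it contains $\cl(S)$, and the first assertion follows.

Now let $S\subseteq\HH_D(a,y)$, let $s,s'\in S$ and let $w\in[s,s']$. The triangle inequality and Fact \ref{fact:hyp}(1) give $(w|s)_a\ge(s|s')_a\ge D-\delta$, and then $(w|y)_a\ge D-2\delta$. The second assertion follows because $(\cdot|y)_a$ is $1$-Lipschitz.
\end{proof}

\begin{obs}\label{obs:two}
If $S\subseteq\HH_{40\delta}(a,y_1)\cup\HH_{40\delta}(a,y_2)$, then $a\notin\cl(S)$.
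\end{obs}

\begin{proof}
Suppose first that $(y_1|y_2)_a\ge8\delta$. Then $S\subseteq\HH_{7\delta}(a,y_1)$ by Fact \ref{fact:hyp}(1). So $\cl(S)$ lies in $\HH_\delta(a,y_1)$, which misses $a$.

Suppose next that $(y_1|y_2)_a<8\delta$. The closure $A_i$ of $S\cap\HH_{40\delta}(a,y_i)$ lies in $\HH_{34\delta}(a,y_i)$. For $z_1\in A_1$ and $z_2\in A_2$, two applications of Fact \ref{fact:hyp}(1) give $(z_1|z_2)_a<10\delta$. Hence $d(z_1,z_2)>68\delta-20\delta>2\ell$. It follows that $A_1\cup A_2$ is closed. This set contains $S$ and misses $a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Let $A:=\cl(S)$, which is finite. An added midpoint lies in the same $\ell$-connected component of $A$ as its parents. Hence each component is the closure of its intersection with $S$, and we may assume that $A$ is $\ell$-connected.

Apply Proposition \ref{prop:magic} to $A$ with $\epsilon=1/2$ and $D=53\delta$, obtaining $N$ and $A'$. Let $a\in A'$ and let $y_1,y_2$ be the associated points. By Observation \ref{obs:two}, some $s\in S$ satisfies $(s|y_i)_a<40\delta$ for $i=1,2$. The same inequalities hold for all points of $[a,s]$. So $\NN_{13\delta}([a,s])$ misses both halfspaces $\HH_{53\delta}(a,y_i)$, and it contains at most $N$ points of $A$.

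By Observation \ref{obs:chain}, each vertex of $[a,s]$ is within $13\delta$ of one of these points. One point serves at most $26\delta+1$ vertices of $[a,s]$. Hence $d(a,s)\le27\delta N$, and
\[
\#A\le2\,\#A'\le2\vol(27\delta N)\cdot\#S.\qedhere
\]
\end{proof}

\section{Barriers for sparse random sets}\label{sec:barrier}

We now pass from finite sets to sparse factors. Following the idea of \cite{Fra25}, we let each point of the factor distribute weight among the labels that are responsible for its presence. Nearby points distribute their weights almost identically. The points that give a large weight to a fixed label then form a finite set with small boundary, on average.

Let $(T_z)_{z\in V}$ be i.i.d.\ uniform on $(0,1)$ and independent of the labels. Order the signs $\zeta_{z,i}$ by increasing value of $i+T_z$. Let $\cA$ be an event of positive probability that is determined by finitely many labels. Almost surely on $\cA$, we can define
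\[
b^{\cA}_{z,i}:=\E_{\Prob(\cdot\mid\cA)}\big[\zeta_{z,i}\,\big|\,T\text{ and all signs preceding }\zeta_{z,i}\big].
\]
Note that $b^{\cA}_{z,i}=0$ if $\cA$ does not depend on the label of $z$. For null events we put $b^{\cA}=0$. We write $\|\cdot\|$ for the $\ell^2$-norm over the pairs $(z,i)$, and we put $\Phi(t):=t\log(1/t)$. This function is increasing on $[0,1/e]$ and is bounded by $1/e$.

\begin{lem}\label{lem:info}
For events $\cA'\subseteq\cA$ determined by finitely many labels,
\begin{gather}
\Phi(\Prob(\cA))\le\E\big[\|b^{\cA}\|^2;\cA\big]\le2\Phi(\Prob(\cA)),\label{eqn:info1}\\
\E\big[\|b^{\cA'}-b^{\cA}\|^2;\cA'\big]\le\Prob(\cA).\label{eqn:info2}
\end{gather}
\end{lem}

\begin{proof}
We may assume that the events have positive probability. Fix $T$, and list the signs in the relevant labels in order as $\zeta_1,\zeta_2,\dots$. Let $I(b,b')$ be the relative entropy of a sign with mean $b$ with respect to a sign with mean $b'$. The relative entropy of $\Prob(\cdot\mid\cA')$ with respect to $\Prob(\cdot\mid\cA)$ equals $\log(\Prob(\cA)/\Prob(\cA'))$. The chain rule therefore gives
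\[
\E\Big[\sum_jI\big(b^{\cA'}_j,b^{\cA}_j\big);\cA'\Big]=\Prob(\cA')\log\frac{\Prob(\cA)}{\Prob(\cA')}=\Prob(\cA)\,\Phi\Big(\frac{\Prob(\cA')}{\Prob(\cA)}\Big).
\]
Pinsker's inequality $I(b,b')\ge(b-b')^2/2$ and the bound $\Phi\le1/e$ yield \eqref{eqn:info2}. For \eqref{eqn:info1}, apply the same identity to $\cA$ and the sure event, and use $b^2/2\le I(b,0)\le b^2$.
\end{proof}

\begin{prop}\label{prop:sparse}
There exists $\eta_0>0$ such that every finite-range factor $W$ with $\dens(W)\le\eta_0$ satisfies
\[
\Prob\big(x\in\cl(W)\big)\le4K\,\Phi(\dens(W))\qquad(\forall x\in V).
\]
\end{prop}

\begin{proof}
Let $\eta:=\dens(W)$, which we may take to be positive. Let $W=W_0\subseteq W_1\subseteq\cdots$ be the stages in Definition \ref{dfn:closure}. Each $W_n$ is a finite-range factor, and
\begin{equation}\label{eqn:step}
\dens(W_{n+1})\le\vol(\ell)\dens(W_n).
\end{equation}

\begin{claim}\label{claim:gap}
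There exists $\sigma_0\in(0,1/e)$, depending only on $\Gamma$, such that $\dens(W_n)\le\sigma_0$ implies $\dens(W_n)\le4K\Phi(\eta)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:gap}]
Let $S\subseteq W_n$ be finite. Let $S'$ consist of those points of $S$ that lie in $W$ or within distance $\ell$ of $W_n\setminus S$. A point of $S\setminus S'$ has two parents from an earlier stage, and both are in $S$. Induction on the stage gives $S\subseteq\cl(S')$. By Proposition \ref{prop:linear},
\begin{equation}\label{eqn:finiteS}
\#S\le K\sum_{x\in S}\Big(1_{\{x\in W\}}+\#\big(B_\ell(x)\cap W_n\setminus S\big)\Big).
\end{equation}

Put $\cA_x:=\{x\in W_n\}$ and $b^x:=b^{\cA_x}$, and define
\begin{align*}
\lambda(x,z)&:=1_{\cA_x}\sum_{i\ge1}(b^x_{z,i})^2,\\
\lambda'(x,z)&:=1_{\{x\in W\}}\lambda(x,z)+\sum_{y\in B_\ell(x)}1_{\cA_x\cap\cA_y}\,|\lambda(x,z)-\lambda(y,z)|.
\end{align*}
For $z\in V$ and $s>0$, the set $\{x:\lambda(x,z)>s\}$ is a finite subset of $W_n$, because $W_n$ has finite range. Apply \eqref{eqn:finiteS} to this set and integrate over $s$. We obtain $\sum_x\lambda(x,z)\le K\sum_x\lambda'(x,z)$. The expectations of $\lambda$ and $\lambda'$ are diagonally invariant, so \eqref{eqn:mtp} gives
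\begin{equation}\label{eqn:transport}
\sum_j\alpha_j\,\E\sum_z\lambda(o_j,z)\le K\sum_j\alpha_j\,\E\sum_z\lambda'(o_j,z).
\end{equation}

Write $\sigma:=\dens(W_n)\le1/e$, $L:=\log(1/\sigma)$ and $\alpha:=\min_j\alpha_j$. By \eqref{eqn:info1}, the left side of \eqref{eqn:transport} is at least $\alpha\sigma L$. For the right side, Lemma \ref{lem:info} applied to $\{x\in W\}\subseteq\cA_x$ gives
\[
\E\big[\|b^x\|^2;x\in W\big]\le4\Phi(\eta)+2\sigma.
\]
Comparing both $b^x$ and $b^y$ with $b^{\cA_x\cap\cA_y}$, and using \eqref{eqn:info1} for the second bound, we also get
\[
\E\big[\|b^x-b^y\|^2;\cA_x\cap\cA_y\big]\le4\sigma,\qquad \E\big[\|b^x+b^y\|^2;\cA_x\cap\cA_y\big]\le8\sigma L.
\]
On $\cA_x\cap\cA_y$ we have $\sum_z|\lambda(x,z)-\lambda(y,z)|\le\|b^x-b^y\|\cdot\|b^x+b^y\|$. By the Cauchy--Schwarz inequality, each $y$ thus contributes at most $6\sigma\sqrt L$. Altogether,
\[
\alpha\sigma L\le K\big(4\Phi(\eta)+2\sigma+6\vol(\ell)\,\sigma\sqrt L\big).
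\]
If $\sigma_0$ is small enough, then $\sigma\le\sigma_0$ implies $\alpha L\ge1+K(2+6\vol(\ell)\sqrt L)$. The claim follows.
\end{proof}

Choose $\eta_0\le1/e$ with $4K\vol(\ell)\Phi(\eta_0)\le\sigma_0$. The bound $\dens(W_n)\le4K\Phi(\eta)$ holds for $n=0$. If it holds for $n$, then $\dens(W_{n+1})\le\sigma_0$ by \eqref{eqn:step}, and Claim \ref{claim:gap} gives it for $n+1$. Now let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
Suppose that a path in $W$ joins $x$ to $y$ and that $(x|y)_v\le D$. By Fact \ref{fact:hyp}(3) and Observation \ref{obs:chain}, the set $\cl(W)$ meets $B_{D+14\delta}(v)$. For $\eta\le\eta_0$, this has probability at most $4K\vol(D+14\delta)\Phi(\eta)$, which tends to $0$ with $\eta$.
\end{proof}

\section{Divergence of the susceptibility}\label{sec:diverge}

In this section we prove Proposition \ref{prop:infinite}. The main step is to reverse the first inequality of \eqref{eqn:super} along geodesics. We first upgrade Theorem \ref{thm:barrier} by a Peierls argument on spheres.

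\begin{lem}\label{lem:peierls}
There exists $\eta_1>0$ such that for each $R\ge1$ there is $k_0$ with the following property. If $W$ is a factor of range $R$ and density at most $\eta_1$, then for all $v\in V$ and integers $k\ge k_0$,
\[
\Prob\big(W\setminus B_k(v)\text{ contains a path of $\rho_v$-diameter at least }k^{-3}\big)\le e^{-k^2}.
\]
\end{lem}

\begin{proof}
Let $\eta_1$ be given by Theorem \ref{thm:barrier} for $D=\delta$ and $\epsilon=(e\vol(\delta)^2)^{-\vol(5\delta)}$. Let $k>R$ and $j:=k-R$. For each vertex $y\notin B_k(v)$, choose a geodesic $[v,y]$ and let $\pi(y)$ be its vertex at distance $j$ from $v$. For $y,y'\notin B_k(v)$ we have:
\begin{enumerate}
\item[(a)] if $d(y,y')\le2R$, then $d(\pi(y),\pi(y'))\le\delta$;
\item[(b)] if $d(\pi(y),\pi(y'))>\delta$, then $(y|y')_{\pi(y)}\le\delta$.
\end{enumerate}
In (a) we have $(y|y')_v\ge j$, so Fact \ref{fact:hyp}(2) applies. In (b) the same fact forces $(y|y')_v<j$, that is, $d(y,\pi(y))<(v|y')_y$. Applying it again at $y$ shows that $\pi(y)$ is within $\delta$ of $[y,y']$.

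For a vertex $w$, let $\mathcal E_w$ be the event that some path in $W\cap\pi^{-1}(B_{2\delta}(w))$ has endpoints $y,y'$ with $(y|y')_w\le\delta$. Then $\Prob(\mathcal E_w)\le\epsilon$. By (a), events $\mathcal E_w$ whose indices are pairwise more than $5\delta$ apart depend on disjoint sets of labels. Hence they are independent.

Let $\gamma$ be a path in $W\setminus B_k(v)$. By (a), the set $\pi(\gamma)$ is $\delta$-connected. If $\#\pi(\gamma)>\vol(\delta)$, then $\mathcal E_w$ occurs for each $w\in\pi(\gamma)$. Indeed, we can follow $\gamma$ from a vertex of $\pi^{-1}(w)$ until its projection first leaves $B_\delta(w)$, and then use (a) and (b).

A given vertex belongs to at most $\vol(\delta)^{2N}$ sets that are $\delta$-connected and have $N$ elements, as one sees by walking around a spanning tree. Each such set contains at least $N/\vol(5\delta)$ points that are pairwise more than $5\delta$ apart. So for $N>\vol(\delta)$,
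\[
\Prob\big(\#\pi(\gamma)\ge N\text{ for some }\gamma\big)\le\vol(k)\vol(\delta)^{2N}\epsilon^{N/\vol(5\delta)}\le\vol(1)^ke^{-N}.
\]

Finally, \eqref{eqn:visual} gives $\rho_v(y,\pi(y))\le2^{-j/\delta}$. It also gives $\rho_v(w,w')\le2\cdot2^{-j/\delta}$ for $w,w'\in\pi(\gamma)$ with $d(w,w')\le\delta$. Thus the $\rho_v$-diameter of $\gamma$ is at most $2\cdot2^{-j/\delta}\,\#\pi(\gamma)$. If the diameter is at least $k^{-3}$, then $\#\pi(\gamma)\ge\frac12k^{-3}2^{(k-R)/\delta}$. This grows exponentially in $k$, and the lemma follows.
\end{proof}

For the rest of the section, assume that $\theta(p_c)=0$. Take $r$, $p_1$ and $W$ from Lemma \ref{lem:coupling} with $p_0=p_c$ and $\eta=\eta_1$, and take $k_0$ for the range of $W$. We consider $p\in[p_c,p_1]$, and \emph{no constant below depends on $p$}.

Fix an integer $k_1\ge\max\{k_0,20\}$ such that $2^{-(k-r)/\delta}\le k^{-3}$ for all $k\ge k_1$. Since $(y|y')_v\ge d(v,y)-d(y,y')$, we have
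\begin{equation}\label{eqn:small}
\rho_v(y,y')\le k^{-3}\qquad\big(k\ge k_1,\ y\notin B_k(v),\ y'\in B_r(y)\big).
\end{equation}

\begin{lem}\label{lem:shell}
Let $x,v\in V$, $f:=\rho_v(x,\cdot)$, $k\ge k_1$ and $t'\ge t+5k^{-3}$. Condition $\phi^w_p$ on the edges that do not touch $\Lambda:=\{t<f\le t'\}$. Then the probability that an open path avoiding $B_k(v)$ joins $\{f\le t\}$ to $\{f>t'\}$ is at most $e^{-k^2}$.
\end{lem}

\begin{proof}
Put $s:=k^{-3}$. Along such a path, $f$ changes by at most $s$ in each step, by \eqref{eqn:small}. So there is a subpath on which $t+s<f\le t'-s$, which starts in $\{f\le t+2s\}$ and ends in $\{f>t'-2s\}$. This subpath has $\rho_v$-diameter at least $s$. Each of its vertices $y$ satisfies $B_r(y)\subseteq\Lambda$ by \eqref{eqn:small}, and $y$ $r$-escapes because the whole path leaves $\Lambda$.

For finite $\Lambda'\subseteq\Lambda$, consider the event that some path outside $B_k(v)$, of $\rho_v$-diameter at least $s$, consists of $r$-escaping vertices $y$ with $B_r(y)\subseteq\Lambda'$. This event is increasing and depends only on edges touching $\Lambda'$. By Fact \ref{fact:infinite}(2), Lemma \ref{lem:coupling} and Lemma \ref{lem:peierls}, its conditional probability is at most $e^{-k^2}$. Now let $\Lambda'\nearrow\Lambda$.
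\end{proof}

With $\kappa:=\vol(1)/\hat p_c$, a union bound and \eqref{eqn:super} give
\begin{equation}\label{eqn:ball}
\phi^w_p\big(x\lr B_k(v)\big)\le\kappa^k\,\tau_p(x,v).
\end{equation}

\begin{lem}\label{lem:arm}
There exists $C_1$ such that for all $x,v\in V$,
\[
\phi^w_p\big(x\lr\{y:\rho_v(x,y)>1/20\}\big)\le C_1\,\tau_p(x,v).
\]
\end{lem}

\begin{proof}
Let $f:=\rho_v(x,\cdot)$. Let $\mathcal G_k$ be the event that an open path inside $\{f\le1/k\}$ joins $x$ to $B_{k+1}(v)$. It is sure when $k\ge d(x,v)$. So either $\mathcal G_{k_1}$ occurs, or $\mathcal G_{k+1}\setminus\mathcal G_k$ occurs for some $k\ge k_1$.

In the latter case, take an open path from $x$ to $\{f>1/20\}$ and stop it when it first leaves $\{f\le1/k\}$. As $\mathcal G_k$ fails, the stopped path avoids $B_k(v)$. Lemma \ref{lem:shell} applies with $t=1/(k+1)$ and $t'=1/k$, and $\mathcal G_{k+1}$ depends only on edges that do not touch the corresponding set $\Lambda$. By \eqref{eqn:ball}, the probability in question is at most
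\[
\phi^w_p(\mathcal G_{k_1})+\sum_{k\ge k_1}e^{-k^2}\phi^w_p(\mathcal G_{k+1})\le\Big(\kappa^{k_1+1}+\sum_{k\ge k_1}\kappa^{k+2}e^{-k^2}\Big)\tau_p(x,v).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:ancona}
There exists $C$ such that $\tau_p(x,z)\le C\,\tau_p(x,v)\,\tau_p(v,z)$ for all vertices $x,z$ and $v\in[x,z]$.
\end{lem}

\begin{proof}
Let $B:=B_{k_1}(v)$. If $x$ or $z$ lies in $B$, then \eqref{eqn:super} gives the result with $C=\hat p_c^{\,-2k_1}$. Otherwise, put
\[
U:=\{y\notin B:\rho_v(x,y)\le1/10\},\qquad U':=\{y\notin B:\rho_v(z,y)\le1/10\}.
\]
Since $\rho_v(x,z)\ge1/4$, we have $\rho_v(x,\cdot)>1/8$ on $U'$. Let $\cA$ be the event that an open path inside $U$ joins $x$ to a vertex with a neighbor outside $U$. Define $\cA'$ in the same way for $z$ and $U'$. Then $\{x\lr z\}\subseteq\cA\cap\cA'$.

By \eqref{eqn:small}, a vertex $y\in U$ with a neighbor outside $U$ either lies in $B_{k_1+1}(v)$ or satisfies $\rho_v(x,y)>1/20$. So \eqref{eqn:ball} and Lemma \ref{lem:arm} give, with $C_2:=C_1+\kappa^{k_1+1}$,
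\[
\phi^w_p(\cA)\le C_2\,\tau_p(x,v),\qquad\phi^w_p(\cA')\le C_2\,\tau_p(v,z).
\]

Now condition on $\cA\cap\cA'$. By Lemma \ref{lem:shell} with $t=1/10$ and $t'=1/8$, with probability at least $1/2$ no open path avoiding $B$ joins $U$ to $U'$. None of these three events depends on the edges touching $B$. Given all three, those edges are all closed with probability at least $c:=(1-p_1)^{\vol(1)\vol(k_1)}$, and in that case $U\nlr U'$. By Lemma \ref{lem:distinct},
\[
\frac c2\,\tau_p(x,z)\le\phi^w_p\big(\cA\cap\cA'\cap\{U\nlr U'\}\big)\le C_2^2\,\tau_p(x,v)\,\tau_p(v,z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:infinite}]
Let $p\in(p_c,p_1]$ and $Z_p(n):=\max_x\sum_{y:\,d(x,y)=n}\tau_p(x,y)$. Lemma \ref{lem:ancona} gives $Z_p(n+n')\le CZ_p(n)Z_p(n')$. An infinite cluster containing $x$ meets every sphere around $x$. Hence, for all $j,n\ge1$,
\[
0<C\theta(p)\le CZ_p(jn)\le\big(CZ_p(n)\big)^j.
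\]
Letting $j\to\infty$, we see that $Z_p(n)\ge1/C$.

Next, let $\Lambda=B_m(x)$ contain $y$. By Fact \ref{fact:infinite}(2), and by Fact \ref{fact:finite}(5) applied to the cluster of the ghost,
\[
\tau_p(x,y)\le\phi^w_{\Lambda,p}(x\lr\gh\text{ or }x\lr y)\le\phi^w_{\Lambda,p}(x\lr\gh)+\phi^f_{\Lambda,p}(x\lr y).
\]
Let $p\searrow p_c$ and then $m\to\infty$. Since $\theta(p_c)=0$, we get $\limsup_{p\searrow p_c}\tau_p(x,y)\le\tau^f_{p_c}(x,y)$. So for every $n\ge1$, one of the finitely many orbit representatives $x$ satisfies
\[
\sum_{y:\,d(x,y)=n}\tau^f_{p_c}(x,y)\ge1/C.
\]
Some representative occurs for infinitely many $n$, and hence $\chi_{p_c}=\infty$.
\end{proof}

\section{Splitting and merging the ghost}\label{sec:merge}

It remains to prove Proposition \ref{prop:finite}. The first lemma divides a measure into two comparable parts separated by a light barrier. As in \cite{Hut19} and \cite{CS25}, the barrier is found by the pigeonhole principle among many nested ones. Put $c_0:=1/\vol(5\delta)\le1/3$. It is important that $c_0$ does not depend on $\epsilon$ below.

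\begin{lem}\label{lem:split}
For each $\epsilon>0$ there exists $D$ with the following property. Let $\mu$ be a probability measure on a finite set $Y\subseteq V$ whose atoms are at most $1/2$. Then there exist $v\in V$ and disjoint $Y_1,Y_2\subseteq Y$ such that:
\begin{enumerate}
\item $\mu(Y_1)\ge c_0$, $\mu(Y_2)\ge c_0$ and $\mu(Y_1)+\mu(Y_2)\ge1-\epsilon$;
\item $(y_1|y_2)_v\le D$ for all $y_1\in Y_1$ and $y_2\in Y_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v$ be a vertex that minimizes $\sum_y\mu(y)d(v,y)$. We first show that $\mu(\HH)\le2/3$ for each halfspace $\HH=\HH_{2\delta}(v,s)$. We may assume that $\HH$ is nonempty, so that $[v,s]$ has a vertex $v'$ at distance $2\delta$ from $v$. By Fact \ref{fact:hyp}(2), $d(v',y)\le d(v,y)-\delta$ for $y\in\HH$. For all other $y$ we have $d(v',y)\le d(v,y)+2\delta$. The minimality of $v$ gives $\mu(\HH)\le2(1-\mu(\HH))$, as required.

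By \eqref{eqn:visual}, the closed $\rho_v$-ball of radius $1/16$ around a vertex $s$ is either $\{s\}$ or a subset of $\HH_{2\delta}(v,s)$. So it has mass at most $2/3$. On the other hand, the closed $\rho_v$-balls of radius $1/32$ with centers in $B_{5\delta}(v)$ cover $V$, because a vertex $y\notin B_{5\delta}(v)$ is covered by the center on $[v,y]$ at distance $5\delta$ from $v$. One of these balls has mass at least $c_0$. Let $s$ be its center and let $f:=\rho_v(s,\cdot)$.

Divide $(1/32,1/16]$ into $n:=\lceil1/\epsilon\rceil$ equal intervals. For one of them, say $(t,t']$, the set $\{t<f\le t'\}$ has mass at most $\epsilon$. Then $Y_1:=Y\cap\{f\le t\}$ and $Y_2:=Y\cap\{f>t'\}$ satisfy Item (1). Their $\rho_v$-distance is at least $1/(32n)$, so Item (2) holds with $D=\delta\log_2(32n)$.
\end{proof}

The second lemma extends the familiar rule $\oplus$ for trees to arbitrary graphs.

\begin{lem}\label{lem:merge}
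Let $\psi$ be the random-cluster measure on a finite graph with distinct vertices $o,\gh_1,\gh_2$. Let $\psi'$ be the measure obtained after identifying $\gh_1$ and $\gh_2$ to a vertex $\gh$. Put
\[
a_i:=\psi(o\lr\gh_i),\qquad t:=\psi(o\lr\gh_1,\ o\lr\gh_2),\qquad t':=\psi(\gh_1\lr\gh_2,\ o\nlr\gh_1).
\]
Then $t\ge a_1a_2$ and
\[
\psi'(o\lr\gh)=\frac{a_1+a_2+(q-2)t}{1+(q-1)(t+t')}.
\]
\end{lem}

\begin{proof}
The inequality is FKG. The identification lowers the number of clusters by one unless $\gh_1\lr\gh_2$. So the density of $\psi'$ with respect to $\psi$ is proportional to $1+(q-1)1_{\{\gh_1\lr\gh_2\}}$. The total integral of this function is the denominator above. Its integral over $\{o\lr\gh_1\}\cup\{o\lr\gh_2\}$ is $(a_1+a_2-t)+(q-1)t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
We fix the constants in the following order. First, let
\[
u_+:=\frac{q-2}{2(q-1)},\qquad u_-:=\hat p\,u_+,\qquad\epsilon:=\frac{(q-2)\,c_0^2\,u_-}{2q}.
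\]
Take $D$ from Lemma \ref{lem:split}, and then take $\eta<u_-/2$ from Theorem \ref{thm:barrier} for $D$ and $\epsilon$. Since $\theta(p)=0$, Lemma \ref{lem:coupling} with $p_0=p$ provides $r$, $h_1$ and $W$. Lastly, choose $h\in(0,h_1]$ with $\hat h\le u_-/2$.

Fix a finite set $\Lambda\subseteq V$ and a vertex $o\in\Lambda$. For $Y\subseteq\Lambda$, take the subgraph induced by $\Lambda$ and join a ghost $\gh$ to each vertex of $Y$ by an edge with parameter $h$. Let $\psi^Y$ be the random-cluster measure of this graph, so that $\psi^\emptyset=\phi^f_{\Lambda,p}$. For disjoint $Y_1,Y_2\subseteq\Lambda$, define $\psi^{Y_1,Y_2}$ in the same way with two ghosts, where $\gh_i$ is joined to $Y_i$.

All these measures are dominated by $\phi^w_{\Lambda',p,h}$ with $\Lambda':=\bigcup_{x\in\Lambda}B_r(x)$. Recall that a vertex connected to the ghost $r$-escapes. Lemma \ref{lem:coupling} therefore gives
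\begin{align}
\psi^Y(o\lr\gh)&\le\Prob(o\in W)<u_-/2,\label{eqn:one}\\
\psi^{Y_1,Y_2}(\gh_1\lr\gh_2)&\le\Prob(\text{some path in $W$ joins $Y_1$ to $Y_2$}).\label{eqn:two}
\end{align}

An \emph{exploration} $\xi$ prescribes the states of some edges inside $\Lambda$, subject to one condition: each prescribed edge touches the set $\mathcal K(\xi)$ of vertices joined to $o$ by prescribed open edges. We also regard $\xi$ as an event, and we define
\[
m(\xi,Y):=\psi^Y(o\lr\gh\mid\xi),\qquad u(\xi,Y):=\hat h\sum_{y\in Y}\psi^\emptyset(o\lr y\mid\xi).
\]

\begin{claim}\label{claim:main}
If $u(\xi,Y)\le u_+$, then $m(\xi,Y)\ge u(\xi,Y)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:main}]
We use induction on the sum of $\#Y$ and the number of unprescribed edges inside $\Lambda$. Write $u:=u(\xi,Y)$. There are three cases, and the first one includes the base of the induction.

\medskip
\noindent\emph{Case 1: $u\le u_-$, and every edge inside $\Lambda$ that touches $\mathcal K(\xi)$ is prescribed.}
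Let $n:=\#(\mathcal K(\xi)\cap Y)$, so that $u=n\hat h$. After deletion and contraction, $\mathcal K(\xi)$ becomes a single vertex whose only edges are $n$ parallel edges to $\gh$. Hence
\[
m(\xi,Y)=F(ns_0),\qquad\text{where }F(s):=\frac{e^s-1}{e^s+q-1}\text{ and }s_0:=-\log(1-h).
\]
The function $F$ is increasing, and it is convex on $[0,\log(q-1)]$. Moreover, $F(0)=0$, $F(s_0)=\hat h$ and $F(\log(q-1))=u_+$. It follows that $F(ns_0)\ge\min\{n\hat h,u_+\}=u$.

\medskip
\noindent\emph{Case 2: $u\le u_-$, and some unprescribed edge $e$ inside $\Lambda$ touches $\mathcal K(\xi)$.}
Let $\xi^1$ and $\xi^0$ be the explorations that further prescribe $e$ to be open and closed, respectively. Let $w$ and $w'$ be the probabilities that $e$ is open under $\psi^\emptyset(\cdot\mid\xi)$ and $\psi^Y(\cdot\mid\xi)$. By Fact \ref{fact:finite}, we have $w'\ge w\ge\hat p$, and both $m(\cdot,Y)$ and $u(\cdot,Y)$ are at least as large at $\xi^1$ as at $\xi^0$. Since
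\[
u=w\,u(\xi^1,Y)+(1-w)\,u(\xi^0,Y),
\]
we have $u(\xi^0,Y)\le u(\xi^1,Y)\le u_-/\hat p=u_+$. So the induction hypothesis applies to both explorations, and
\begin{align*}
m(\xi,Y)&=w'\,m(\xi^1,Y)+(1-w')\,m(\xi^0,Y)\\
&\ge w\,m(\xi^1,Y)+(1-w)\,m(\xi^0,Y)\ge u.
\end{align*}

\medskip
\noindent\emph{Case 3: $u_-<u\le u_+$.}
The formula $\mu(y):=\hat h\,\psi^\emptyset(o\lr y\mid\xi)/u$ defines a probability measure on $Y$ with atoms at most $1/2$. Let $Y_1,Y_2$ be given by Lemma \ref{lem:split}, and put $u_i:=u(\xi,Y_i)=\mu(Y_i)u$. Then
\[
c_0u\le u_i\le u_+,\qquad u_1+u_2\ge(1-\epsilon)u.
\]
Both $Y_i$ are proper subsets of $Y$, so $m(\xi,Y_i)\ge u_i$ by induction.

By Fact \ref{fact:finite}(2), we may apply Lemma \ref{lem:merge} to $\psi:=\psi^{Y_1,Y_2}(\cdot\mid\xi)$. Adding the other ghost increases the measure, so $a_i\ge m(\xi,Y_i)\ge u_i$. Consequently $t\ge c_0^2u^2$.

To bound $t'$, condition further on the whole cluster of $o$ and on the states of the edges touching it. These edges include all those prescribed by $\xi$. If the cluster contains neither ghost, Fact \ref{fact:finite}(5) bounds the conditional probability of $\gh_1\lr\gh_2$ by the \emph{unconditional} probability $\psi^{Y_1,Y_2}(\gh_1\lr\gh_2)$. By \eqref{eqn:two}, Lemma \ref{lem:split}(2) and Theorem \ref{thm:barrier}, we conclude that $t'\le\epsilon$.

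Since $(q-1)u\le(q-2)/2$, these estimates give
\begin{align*}
a_1+a_2+(q-2)t-u\big(1+(q-1)(t+t')\big)&\ge\frac{q-2}{2}\,t-q\epsilon u\\
&\ge u\Big(\frac{q-2}{2}\,c_0^2\,u_--q\epsilon\Big)=0.
\end{align*}
By Lemma \ref{lem:merge}, this means that $m(\xi,Y_1\cup Y_2)\ge u$. Finally, $m(\xi,Y)\ge m(\xi,Y_1\cup Y_2)$ by Fact \ref{fact:finite}(4).
\end{proof}

Let $\xi_0$ be the exploration that prescribes nothing, and suppose that $u(\xi_0,\Lambda)>u_-$. Adding one vertex to $Y$ increases $u(\xi_0,Y)$ by at most $\hat h\le u_-/2$. So some $Y\subseteq\Lambda$ satisfies $u_-/2\le u(\xi_0,Y)\le u_-$. Claim \ref{claim:main} then gives $\psi^Y(o\lr\gh)\ge u_-/2$, which contradicts \eqref{eqn:one}. Therefore
\[
\sum_{y\in\Lambda}\phi^f_{\Lambda,p}(o\lr y)\le u_-/\hat h.
\]
The right side depends on neither $o$ nor $\Lambda$. Letting $\Lambda\nearrow V$, we obtain $\chi_p\le u_-/\hat h<\infty$.
\end{proof}

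Propositions \ref{prop:infinite} and \ref{prop:finite} are now both established, and Theorem \ref{thm:main} follows as explained in Subsection \ref{sub:strategy}.

\appendix
\section{Proofs of Lemmas \ref{lem:distinct} and \ref{lem:coupling}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:distinct}]
By monotone convergence we may assume that $\cA$ is local. Let $\Lambda$ be a finite set such that $\cA$ depends only on edges inside $U\cap\Lambda$. Let $\mathcal K$ be the union of the clusters of the vertices of $U'$. Condition first on the edges that do not touch $\Lambda$, and then on $\mathcal K$ and the states of all edges touching $\mathcal K$. This determines whether $\cA'\cap\{U\nlr U'\}$ occurs.

By Facts \ref{fact:infinite}(2) and \ref{fact:finite}(2), the remaining edges follow the random-cluster measure of the graph they span, with identifications only among vertices outside $\Lambda$. This law is dominated by $\phi^w_{\Lambda,p}$. When $U\nlr U'$, every edge on which $\cA$ depends is among the remaining ones. Hence
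\[
\phi^w_p\big(\cA\cap\cA'\cap\{U\nlr U'\}\big)\le\phi^w_{\Lambda,p}(\cA)\,\phi^w_p(\cA').
\]
Now let $\Lambda\nearrow V$ and use Fact \ref{fact:infinite}(1).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:coupling}]
By Fact \ref{fact:infinite}(1) and quasi-transitivity, there is $r\ge1$ with $\phi^w_{B_r(x),p_0}(x\lr\gh)<\eta$ for all $x$. Finite-volume probabilities are continuous in the parameters. So there are $p_1>p_0$ and $h_1>0$ with $\phi^w_{B_r(x),p_1,h_1}(x\lr\gh)\le\eta$ for all $x$. By monotonicity, it suffices to treat $p=p_1$ and $h=h_1$.

Give each edge of $\Gamma$, and the ghost edge at each vertex, an independent rate-one Poisson process on $(-\infty,0]$ with uniform marks in $[0,1]$. These processes can be produced from the labels by an equivariant rule of bounded radius, as follows. Split the label of each vertex into a uniform variable and a list of marked processes indexed by $0,1,2,\dots$. The ghost edge uses entry $0$. An edge of $\Gamma$ uses the list of its endpoint with the larger uniform variable, at the index given by the rank of the other endpoint among the neighbors. (Parallel edges, if any, may first be merged into one.)

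For finite $\Lambda$, run the heat-bath dynamics of $\phi^w_{\Lambda,p,h}$. At each of its Poisson times, an edge is set to be open exactly when its mark is at most its conditional probability of being open. Almost surely there is a unit time interval in which every edge is updated and all marks exceed $\max\{p,h\}$. At the end of such an interval all edges are closed. So the state at time $0$ does not depend on the starting state, provided that the starting time is early enough. Call this state $\omega_\Lambda$. It has law $\phi^w_{\Lambda,p,h}$, and it depends only on the processes of edges touching $\Lambda$.

If $\Lambda'\subseteq\Lambda$, then the graph for $\Lambda'$ is obtained from the graph for $\Lambda$ by identifying vertices. Hence the updates preserve the order between the two dynamics, and $\omega_\Lambda\le\omega_{\Lambda'}$ on the edges touching $\Lambda'$. Define
\[
W:=\{x\in V:x\lr\gh\text{ in }\omega_{B_r(x)}\}.
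\]
This is a finite-range factor of density at most $\eta$. Suppose that $B_r(x)\subseteq\Lambda$ and that $x$ $r$-escapes in $\omega_\Lambda$. Take an escaping open path and stop it when it first leaves $B_r(x)$. The stopped path is open in $\omega_{B_r(x)}$, where it ends at the ghost. Thus $x\in W$.
\end{proof}

\end{document}
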